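\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{theorem}{section}

\newcommand{\on}{\operatorname}
\renewcommand{\d}{\partial}
\newcommand{\Map}{\on{Map}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\tb}{\on{tb}}
\newcommand{\rot}{\on{rot}}
\newcommand{\ncl}[1]{\langle\!\langle #1 \rangle\!\rangle}

\begin{document}

\title{On the undecidability of Legendrian surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether one contact 3-manifold can be obtained from another by Legendrian surgery on a link, and that this persists with either of the two manifolds fixed. The main step is to show that the 1-handles of a Stein cobordism can be removed whenever the fundamental group allows it, at the cost of a lens space summand.
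\end{abstract}

\maketitle

\section{Introduction}

When is a closed contact 3-manifold $(Y_2,\xi_2)$ the result of Legendrian surgery on some link in $(Y_1,\xi_1)$? Is there a test that settles this for any given pair? Is there one, at least, when $Y_1$ is the standard sphere or a tight lens space?

The first of these questions is the subject of Plamenevskaya's paper \cite{Pl}. If $\xi_1$ is overtwisted, a surgery always exists, by a theorem of Etnyre and Honda \cite{EH}. For tight $\xi_1$ there are many obstructions. Those in \cite{Pl} come from Stein fillings, Heegaard Floer contact invariants and Thurston--Bennequin bounds; they show, for instance, that surgery on a nonempty link never returns a tight lens space to itself. Etnyre and Roy \cite{ER} later proved that the length of the continued fraction cannot decrease along a Stein cobordism between tight lens spaces. One might hope that finer invariants will eventually give a complete test. We show that no such test exists.

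\begin{theorem}\label{from}
Let $(Y_1,\xi_1)$ be a contact 3-manifold with an exact symplectic filling, such as the standard $S^3$ or any tight lens space. There is no algorithm that decides whether a given contact 3-manifold can be obtained from $(Y_1,\xi_1)$ by Legendrian surgery on a link. If $(Y_1,\xi_1)$ is Stein fillable, this remains true for inputs that are known to be hyperbolic and Stein fillable.
\end{theorem}

Thus, for surgeries that start from a given contact lens space, the problem is decidable exactly when the lens space is overtwisted. We can also fix the other end.

\begin{theorem}\label{to}
There is a Stein fillable contact structure $\xi_2$ on a hyperbolic 3-manifold $Y_2$ with the following property. No algorithm decides whether $(Y_2,\xi_2)$ can be obtained from a given Stein fillable contact 3-manifold by Legendrian surgery on a link.
\end{theorem}

(Contact manifolds are handed to an algorithm as contact $(\pm1)$-surgery diagrams in the standard $S^3$. Lens spaces are oriented so that $L(p,q)$ is the $-p/q$ surgery on the unknot. The space $L(p,p-1)$ always carries its unique tight contact structure \cite{Ho}.)

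Undecidability results for symplectic and contact manifolds of high dimension were proved by Seidel \cite{Se}. In dimension three, the fundamental group of the manifold itself cannot be used in this way, and the underlying smooth manifolds can be recognized algorithmically \cite{Ku}. We use fundamental groups of \emph{fillings}. A theorem of Christian and Menke \cite{CM} gives contact manifolds all of whose exact fillings surject, on $\pi_1$, onto a prescribed group. This obstructs Legendrian surgery, since the trace of a surgery has no 1-handles.

The difficulty lies in the converse. A simply connected Stein filling may still need 1-handles, and its boundary may fail to be a Legendrian surgery on $S^3$ (Example \ref{mazur}). Our main geometric result says that this phenomenon is unstable.

\begin{theorem}\label{trade}
Let $W$ be a Stein cobordism from $(Y_1,\xi_1)$ to $(Y_2,\xi_2)$ such that $\pi_1(Y_1)\to\pi_1(W)$ is onto. Then for all sufficiently large $p$, the manifold $(Y_2,\xi_2)\#L(p,p-1)$ can be obtained from $(Y_1,\xi_1)$ by Legendrian surgery on a link.
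\end{theorem}

The proof gives no computable bound on $p$. We get around this by replacing all the lens spaces $L(p,p-1)$ with a single manifold, which leads to an exact criterion.

\begin{theorem}\label{criterion}
There is a Stein fillable contact 3-manifold $U$ such that the following are equivalent for every contact 3-manifold $Y$ and every $n\geq0$.

(a) $Y$ has a Stein filling whose fundamental group can be generated by $n$ elements.

(b) For all large $p$, $Y\#L(p,p-1)$ is a Legendrian surgery on the tight $\#^nS^1\times S^2$.

(c) $Y\#U$ is a Legendrian surgery on the tight $\#^nS^1\times S^2$.
\end{theorem}

Several ideas in the proofs are borrowed. The use of spare 2-handles to carry out a computation in a group goes back to Markov \cite{Ma}; his summands $S^2\times S^2$ cannot occur in a Stein surface, and chains of $(-2)$-spheres take their place here. (Compare \cite{Laz} for the simplification of Weinstein handlebodies in higher dimensions.) The manifold $U$ comes from the commutator relation behind the arbitrarily long positive factorizations of \cite{BKM,BV,DKP,BMV}. The group theory in Theorem \ref{to} is a variation on Mihailova's fiber products \cite[Section IV.4]{LS}.

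Familiarity with Legendrian surgery, Stein handlebodies \cite{Go,CE} and open books is assumed. The deeper results that we need are stated where they are first used.

\section{Obstructions from the fundamental group}\label{groups}

Contact manifolds are closed, connected, cooriented and 3-dimensional. They are considered up to contactomorphism, and we omit the contact structure from the notation. For a Legendrian link $\Lambda\subset Y$, let $Y(\Lambda)$ be the result of Legendrian surgery on $\Lambda$. We write
$$
Y\prec Y' \quad\text{if } Y'=Y(\Lambda) \text{ for some Legendrian link } \Lambda\subset Y .
$$
A Legendrian link can be isotoped off surgery tori and off Darboux balls. Hence $\prec$ is transitive, and $Y\prec Y'$ implies $Y\#Z\prec Y'\#Z$.

Let $M_n$ be the tight $\#^nS^1\times S^2$, with $M_0=S^3$. It is the boundary of the 4-ball with $n$ Weinstein 1-handles. We denote their belt spheres by $S_1,\dots,S_n$, and the dual generators of $\pi_1(M_n)=F_n$ by $x_1,\dots,x_n$. A Stein cobordism from $Y$ to $Y'$ is built from 1-handles and 2-handles, so it amounts to a description $Y'=(Y\#M_n)(\Lambda)$. Its fundamental group is $(\pi_1(Y)*F_n)/\ncl{\Lambda}$, where $\ncl\Lambda$ is the normal closure of the classes of the components of $\Lambda$. Stein fillings correspond to the case $Y=S^3$.

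Attaching Weinstein 2-handles to a filling gives the basic obstruction.

\begin{lemma}\label{quot}
If $Y\prec Y'$ and $X$ is an exact (or Stein) filling of $Y$, then $Y'$ has an exact (or Stein) filling whose fundamental group is a quotient of $\pi_1(X)$. \qed
\end{lemma}

To apply the lemma, we must control all exact fillings of $Y'$. Let $\Lambda^{(k)}$ be obtained from $\Lambda$ by stabilizing every component $k$ times positively and $k$ times negatively. A link of the form $\Lambda^{(1)}$ is called \emph{doubly stabilized}. We rely on two theorems.

\begin{theorem}[Eliashberg \cite{El}; see also \cite{CE,GNW}]\label{eli}
Suppose that $Y'$ is obtained from a possibly disconnected contact manifold $Y$ by the surgery associated with a Weinstein 1-handle. Then every symplectic filling of $Y'$ is obtained, up to deformation, by attaching this handle to a symplectic filling of $Y$. The same holds for Stein fillings.
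\end{theorem}

\begin{theorem}[Christian--Menke \cite{CM}]\label{menke}
If $K\subset Y$ is a doubly stabilized Legendrian knot, then every exact filling of $Y(K)$ is obtained from an exact filling of $Y$ by attaching a Weinstein 2-handle along $K$.
\end{theorem}

For any contact manifold $Z$, let $w:\pi_1(M_n\#Z)\to F_n$ be the projection. It reads off the intersections of a loop with the spheres $S_i$.

\begin{prop}\label{rigid}
Let $\Lambda\subset M_n\#Z$ be a doubly stabilized Legendrian link, and let $X$ be an exact filling of $(M_n\#Z)(\Lambda)$. Then $\pi_1(X)$ surjects onto $F_n/\ncl{w(\Lambda)}$.
\end{prop}

\begin{proof}
Each component of $\Lambda$ remains doubly stabilized after surgery on any of the others. We can therefore apply Theorem \ref{menke} to the components one at a time. This shows that $X$ is obtained by attaching 2-handles along $\Lambda$ to an exact filling $X_0$ of $M_n\#Z$.

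By Theorem \ref{eli}, applied $n$ times, $X_0$ is obtained from a filling $X_1$ of $Z$ by attaching 1-handles with belt spheres $S_1,\dots,S_n$. Collapse $X_1$ to a point and each of these handles to its core. The resulting map from $X_0$ to a wedge of circles induces a homomorphism $\pi_1(X_0)\to F_n$ that restricts to $w$ on the boundary. This homomorphism is onto, and it descends to a surjection from $\pi_1(X)=\pi_1(X_0)/\ncl\Lambda$ to $F_n/\ncl{w(\Lambda)}$.
\end{proof}

Let $P=\langle x_1,\dots,x_n\mid r_1,\dots,r_k\rangle$ be a finite presentation of a group $G_P$. Draw the front of a Legendrian link in $M_n$ whose components spell the relators, and add two opposite zigzags to each component. Call this link $\Lambda_P$, and put
$$
Y_P=M_n(\Lambda_P).
$$
Then $Y_P$ has a Stein filling with fundamental group $G_P$. Replacing the 1-handles by contact $(+1)$-surgeries on standard unknots \cite{DG}, we can compute a surgery diagram of $Y_P$ from $P$.

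\begin{cor}\label{hyp}
Given a finite presentation $P$ and a contact manifold $Z$, one can compute a contact manifold $\widehat Y=\widehat Y(P,Z)$ such that $\widehat Y$ is hyperbolic, $Y_P\#Z\prec\widehat Y$, and the fundamental group of every exact filling of $\widehat Y$ surjects onto $G_P$.
\end{cor}

\begin{proof}
Consider the Legendrian knots $K\subset (M_n\#Z)-\Lambda_P$ with the following two properties: $w(K)$ is trivial in $G_P$, and surgery on $\Lambda_P\cup K^{(1)}$ gives a hyperbolic manifold. For any such $K$, the surgered manifold satisfies our requirements by Proposition \ref{rigid}.

Such knots exist. By a theorem of Myers \cite{My}, every homotopy class of loops in a closed 3-manifold contains a knot with hyperbolic complement. Take a null-homotopic knot of this kind in $Y_P\#Z$, make it Legendrian, and move it off the surgery tori. Its word is trivial in $G_P$, because $w$ induces a homomorphism $\pi_1(Y_P\#Z)\to G_P$. After sufficiently many stabilizations, Legendrian surgery on it is hyperbolic by Thurston's Dehn surgery theorem.

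The words that are trivial in $G_P$ can be enumerated, and hyperbolicity is decidable \cite{Ku}. So a search through all fronts finds a suitable $K$.
\end{proof}

\section{Surgeries from lens space summands}\label{lens}

In this section we prove Theorem \ref{trade}. We begin with two standard tools.

Call a Legendrian link $C_1\cup\dots\cup C_n\subset Y\#M_n$ \emph{cancelling} if each $C_j$ meets $S_j$ transversely in one point and misses the other belt spheres. For such a link $C$, the 2-handles cancel the 1-handles \cite[Proposition 12.22]{CE}, so that
\begin{equation}\label{cancel}
(Y\#M_n)(C)=Y .
\end{equation}
For any $g_1,\dots,g_n\in\pi_1(Y)$ there is a cancelling link in which $C_j$ represents $x_jg_j^{-1}$. A stabilization of a cancelling link is again cancelling, since the zigzags can be placed away from the spheres.

\begin{theorem}[Fuchs--Tabachnikov \cite{FT}; see \cite{DG}]\label{ft}
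Two Legendrian links in a contact 3-manifold that are smoothly isotopic, as ordered oriented links, have Legendrian isotopic stabilizations.
\end{theorem}

The statement is usually given for knots, in a contact manifold that need not be closed. To deduce it for links, cut the smooth isotopy into steps so short that during each step the components move inside disjoint open solid tori. Choose Legendrian approximations at the division times, and apply the result for knots in each solid torus.

Write $L_p=L(p,p-1)$, with $L_1=S^3$. This is the Legendrian surgery on a linear chain of $p-1$ copies of the standard unknot $O$, which has $\tb=-1$. In particular, $L_3$ is the surgery on a standard Legendrian Hopf link. Let $E_k=S^3(O^{(k)})$. This is a contact structure on $L(2k+2,1)$, and $E_0=L_2$.

\begin{lemma}\label{chains}
If $Z$ is a connected sum of manifolds of the form $L_q$ and $E_k$, then $Z\prec L_p$ for all large $p$.
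\end{lemma}

\begin{proof}
Deleting the $q$-th component from a chain of $q+r-1$ unknots leaves a split union of two chains, with $q-1$ and $r-1$ components. Hence
\begin{equation}\label{add}
L_q\#L_r\prec L_{q+r}.
\end{equation}
In particular $L_q\prec L_{q+1}$. It remains to prove that $E_{k+1}\prec E_k\#L_2$, since induction then gives $E_k\prec L_{2k+2}$.

The manifold $E_k\#L_2$ is the surgery on the split union of $O^{(k)}$ and $O$. Perform the Legendrian handle slide of \cite{DG}, sliding $O^{(k)}$ over $O$ along a short band. This does not change the surgered contact manifold. The new component is a band sum of two split unknots along a trivial band, so it is an unknot. Its surgery coefficient is $-(2k+2)-2$, so it has $\tb=-2k-3$. Its rotation number is zero, because the first Chern class of the Stein handlebody vanishes. By the classification of Legendrian unknots \cite{EF}, the new component is $O^{(k+1)}$. Surgery on this component gives $E_{k+1}$, and surgery on the remaining one then gives $E_k\#L_2$.
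\end{proof}

The summands $L_3$ will pay for crossing changes, and the summands $E_k$ will pay for stabilizations. The first part is a statement in smooth topology.

\begin{lemma}\label{smooth}
Let $\Lambda$ be a Legendrian link in a contact manifold $M$, and let $\Lambda_0\subset M$ be a link each of whose components represents an element of $\ncl\Lambda\subset\pi_1(M)$. Then there are

(1) a union $\Theta$ of standard Legendrian Hopf links, contained in disjoint Darboux balls in $M-\Lambda$, and

(2) a smooth link $J\subset M-(\Lambda\cup\Theta)$,

\noindent such that $J$ is isotopic to $\Lambda_0$ in $M$, and $J$ is a trivial link in $M(\Lambda\cup\Theta)$.
\end{lemma}

\begin{proof}
Start with a trivial link in a ball in $M-\Lambda$, with as many components as $\Lambda_0$. Sliding one of its components over a component $K$ of $\Lambda$ does not change its isotopy class in $M(\Lambda)$. In $\pi_1(M)$, the slide multiplies the class of this component by a conjugate of $[K]^{\pm1}$. Every such conjugate can be obtained by a suitable choice of band. After finitely many slides we get a link $J_1\subset M-\Lambda$ that is trivial in $M(\Lambda)$, and whose components are freely homotopic in $M$ to those of $\Lambda_0$.

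A generic homotopy from $J_1$ to $\Lambda_0$ consists of isotopies and finitely many crossing changes. Each crossing change is a finger move along an arc with endpoints on the link. Pull these arcs back to $J_1$ by the isotopies. By general position, we may take them disjoint from each other and from $\Lambda$. We obtain disjoint balls in $M-\Lambda$, each meeting $J_1$ in two trivial arcs, such that adding a clasp in each ball turns $J_1$ into a link isotopic to $\Lambda_0$ in $M$.

A clasp of either sign is obtained by placing a small Hopf link between the two arcs and band summing each arc with one of its components. Let $\Theta$ be the union of these Hopf links, with framing $-2$ on every component. Form the band sums with the framed push-offs of the components of $\Theta$, and call the result $J$. Then $J$ is isotopic to $\Lambda_0$ in $M$.

On the other hand, $J$ is obtained from $J_1$ by sliding over $\Theta$, so $J$ and $J_1$ are isotopic after surgery on $\Lambda\cup\Theta$. Each Hopf link lies in a small ball disjoint from $\Lambda\cup J_1$, and the discs bounded by $J_1$ in $M(\Lambda)$ can be pushed off these balls. So $J_1$ remains trivial after surgery on $\Theta$, and $J$ is trivial as well.

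Finally, apply a smooth isotopy of $M$, fixed near $\Lambda$, that carries $\Theta$ to a union of standard Legendrian Hopf links in disjoint Darboux balls, and let $J$ move along with it. The framing $-2$ becomes the framing of Legendrian surgery.
\end{proof}

We can now add an arbitrary consequence of the relations $\Lambda$ to a Legendrian surgery diagram.

\begin{prop}\label{flex}
Let $\Lambda$ and $\Lambda_0$ be Legendrian links in a contact manifold $M$. Suppose that each component of $\Lambda_0$ represents an element of $\ncl\Lambda$. Then there are a stabilization $\Lambda'$ of $\Lambda_0$, a Legendrian link $\Lambda''\subset M-\Lambda'$, and an integer $p$, such that
$$
M(\Lambda'\cup\Lambda'')=M(\Lambda)\#L_p
$$
and some sublink of $\Lambda''$ is Legendrian isotopic to $\Lambda$ in $M$. In particular, $M(\Lambda')\prec M(\Lambda)\#L_p$.
\end{prop}

\begin{proof}
Let $\Theta$ and $J$ be given by Lemma \ref{smooth}. Suppose that $\Theta$ consists of $m$ Hopf links and that $J$ has $n$ components. Put
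$$
N=M(\Lambda\cup\Theta)=M(\Lambda)\,\#\,(\#^mL_3).
$$
Let $\Lambda_1$ be a Legendrian link isotopic to $J$ in the complement of the surgery tori. We view it both in $M$ and in $N$, and we perform all of its stabilizations in this complement.

We apply Theorem \ref{ft} twice. First, in $M$, the link $\Lambda_1$ is smoothly isotopic to $\Lambda_0$. After stabilizing $\Lambda_1$, we may assume that it is Legendrian isotopic in $M$ to a stabilization of $\Lambda_0$. This property survives any further stabilization of $\Lambda_1$.

Second, in $N$, the link $\Lambda_1$ is smoothly trivial. After stabilizing it again, we may assume that it is Legendrian isotopic in $N$ to a split union of stabilizations of $O$, lying in disjoint Darboux balls. Add more stabilizations to both links so that each of these unknots becomes $O^{(k)}$, for one large $k$. Then
$$
M(\Lambda_1\cup\Lambda\cup\Theta)=N(\Lambda_1)=M(\Lambda)\,\#\,(\#^mL_3)\,\#\,(\#^nE_k).
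$$
By Lemma \ref{chains}, Legendrian surgery on a further link $\Xi$ turns this manifold into $M(\Lambda)\#L_p$. Move $\Xi$ off the surgery tori, so that it lies in $M$.

There is an ambient contact isotopy of $M$ taking $\Lambda_1$ to a stabilization $\Lambda'$ of $\Lambda_0$. Let $\Lambda''$ be the image of $\Lambda\cup\Theta\cup\Xi$ under this isotopy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trade}]
Write $Y_2=M(\Lambda)$ with $M=Y_1\#M_n$, so that $\pi_1(W)=\pi_1(M)/\ncl\Lambda$. Since $\pi_1(Y_1)\to\pi_1(W)$ is onto, there are $g_j\in\pi_1(Y_1)$ with $x_jg_j^{-1}\in\ncl\Lambda$. Let $\Lambda_0$ be a cancelling link whose components represent these elements.

Proposition \ref{flex} gives a stabilization $\Lambda'$ of $\Lambda_0$ with $M(\Lambda')\prec Y_2\#L_p$ for some $p$. The link $\Lambda'$ is cancelling, so $M(\Lambda')=Y_1$ by (\ref{cancel}). Thus $Y_1\prec Y_2\#L_p$. By (\ref{add}), the same holds for all larger $p$.
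\end{proof}

\begin{example}\label{mazur}
The lens space summand cannot be omitted. Let $K\subset M_1$ be a Legendrian knot that generates $\pi_1(M_1)$ and has hyperbolic complement. For large $k$, the manifold $Y=M_1(K^{(k)})$ is hyperbolic. The only exact filling of $M_1$ is $S^1\times D^3$ \cite{El}, so Theorem \ref{menke} shows that every Stein filling of $Y$ is contractible. Surgery on a nonempty link in $S^3$ gives a filling with $b_2>0$. Hence $Y$ is not a Legendrian surgery on $S^3$. By Theorem \ref{trade}, $Y\#L_p$ is one for all large $p$.
\end{example}

\section{Surgeries from long monodromy factorizations}\label{long}

We now construct the manifold $U$. The relation (\ref{comm}) below is taken from the work on long factorizations in \cite{BKM,BV,DKP,BMV}; we include its short proof.

\begin{prop}\label{absorb}
There is a Stein fillable contact manifold $U$ such that $L_p\prec U$ for every $p\geq1$.
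\end{prop}

\begin{proof}
Let $\Sigma$ be a surface of genus two with one boundary component, viewed as a regular neighborhood of a chain of curves $c_1,c_2,c_3,c_4$. Write $t_i$ for the positive Dehn twist about $c_i$, and $t_\d$ for the boundary twist. Let $d$ and $e$ be the boundary curves of a neighborhood of $c_1\cup c_2\cup c_3$. The chain relations read
$$
(t_1t_2t_3)^4=t_dt_e,\qquad (t_1t_2t_3t_4)^{10}=t_\d .
$$

For $g,h\in\Map(\Sigma)$, write $g\geq h$ if $h^{-1}g$ is a product, possibly empty, of positive twists about nonseparating curves. The set of such products is invariant under conjugation. Hence $g\geq h$ and $g'\geq h'$ imply $gg'\geq hh'$. A positive twist about a nonseparating curve is realized by Legendrian surgery on a copy of that curve in a page. So if $g\geq h$, the contact manifold supported by $(\Sigma,g)$ is a Legendrian surgery on the one supported by $(\Sigma,h)$.

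The curves $c_1,c_3,d,e$ are pairwise disjoint, so the twists about them commute. Put
$$
T=t_1^{-1}t_3^{-1}t_dt_e=(t_3^{-1}t_2t_3)(t_1t_2t_3)^3 .
$$
This is a product of ten positive twists, and $T\geq t_1$.

The curve $c_2$ meets each of $c_1,c_3$ once and misses $d,e$. The curve $c_4$ meets each of $d,e$ once and misses $c_1$. It follows that both $d\cup c_1$ and $c_3\cup e$ have connected complement. So there is $f\in\Map(\Sigma)$ with $f(d)=c_3$ and $f(c_1)=e$. These conditions are unaffected if we multiply $f$ by $t_\d$. Since $t_\d$ is central and $t_\d\geq t_1$, we have $t_\d t_c^{-1}\geq1$ for every nonseparating curve $c$. Twists about such curves generate $\Map(\Sigma)$, and $t_\d\geq t_1t_2t_3t_4$. After multiplying $f$ by a high power of $t_\d$, we may therefore assume that $f\geq t_1t_2t_3t_4$. Let $U$ be the contact manifold supported by $(\Sigma,f)$.

Set $A=t_dt_1^{-1}$. Then $fA^{-1}f^{-1}=t_et_3^{-1}$, so $A^mfA^{-m}f^{-1}=T^m$ for all $m$. That is,
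\begin{equation}\label{comm}
A^mfA^{-m}=T^mf .
\end{equation}
Thus $U$ is also supported by $(\Sigma,T^{p-1}f)$, and
$$
T^{p-1}f\geq t_1^{\,p}\,t_2t_3t_4 .
$$
The open book with monodromy $t_1^{\,p}t_2t_3t_4$ is an iterated positive stabilization of the open book with annular page and $p$ positive twists, which supports $L_p$. Hence $L_p\prec U$. The case $p=1$ shows that $U$ is Stein fillable.
\end{proof}

\begin{remark}
By (\ref{comm}), $U$ is obtained from itself by Legendrian surgery on a link with ten components. Plamenevskaya \cite{Pl} showed that this cannot happen for a fillable planar manifold, by bounding the second Betti numbers of its fillings. The same bound shows that no planar manifold can play the role of $U$ in Proposition \ref{absorb}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{criterion}]
Assume (a). Write $Y=M_s(\Lambda)$, where $F_s/\ncl\Lambda$ is generated by the images of $g_1,\dots,g_n\in F_s$. Attach $n$ new 1-handles, with generators $z_1,\dots,z_n$. Choose a link $C$, disjoint from $\Lambda$ and cancelling for the new handles, whose components represent $z_jg_j^{-1}$. By (\ref{cancel}), applied in $Y\#M_n$, we have
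$$
Y=(M_n\#M_s)(\Lambda\cup C).
$$
This describes a Stein cobordism from $M_n$ to $Y$. Its fundamental group is $F_s/\ncl\Lambda$, and it is generated by $z_1,\dots,z_n$. Theorem \ref{trade} gives (b).

Proposition \ref{absorb} gives $Y\#L_p\prec Y\#U$, so (b) implies (c).

Assume (c). By Lemma \ref{quot}, $Y\#U$ has a Stein filling whose fundamental group is a quotient of $F_n$. By Theorem \ref{eli}, this filling is a boundary connected sum of Stein fillings of $Y$ and of $U$. (A Stein surface has connected boundary, so the filling of $Y\sqcup U$ has two components.) The fundamental group of the filling of $Y$ is again a quotient of $F_n$, which proves (a).
\end{proof}

\section{On the decision problem}\label{decide}

Recall the Adian--Rabin theorem \cite[Section IV.4]{LS}: no algorithm decides whether a finite presentation defines the trivial group. The proof starts from one group with unsolvable word problem and adds a fixed number of generators. So there is an $n\geq2$ such that the problem is already undecidable for presentations with $n$ generators.

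\begin{proof}[Proof of Theorem \ref{from}]
Fix an exact filling $X_1$ of $Y_1$, and suppose that $\pi_1(X_1)$ is generated by $s$ elements. Fix also surgery diagrams for $Y_1$ and $U$. Given a finite presentation $P$, let $P'$ be the obvious presentation of the free product of $s+1$ copies of $G_P$. Use Corollary \ref{hyp} to compute
$$
Y_2=\widehat Y(P',\,U\#Y_1).
$$
This manifold is hyperbolic, and $Y_{P'}\#U\#Y_1\prec Y_2$. In particular, $Y_2$ is Stein fillable if $Y_1$ is. We claim that $Y_1\prec Y_2$ if and only if $G_P$ is trivial.

If $G_P$ is trivial, then $Y_{P'}$ has a simply connected Stein filling. Theorem \ref{criterion}, with $n=0$, gives $S^3\prec Y_{P'}\#U$. Therefore
$$
Y_1\prec Y_{P'}\#U\#Y_1\prec Y_2 .
$$

Conversely, suppose that $Y_1\prec Y_2$. By Lemma \ref{quot}, $Y_2$ has an exact filling whose fundamental group is generated by $s$ elements. By Corollary \ref{hyp}, this group surjects onto $G_{P'}$. If $G_P$ were nontrivial, Grushko's theorem would show that $G_{P'}$ needs at least $s+1$ generators. So $G_P$ is trivial.

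This proves the claim, and the theorem follows from the Adian--Rabin theorem.
\end{proof}

For Theorem \ref{to} the convex end is fixed, so the presentation must be encoded in the concave end. Proposition \ref{flex} stabilizes the link $\Lambda_0$ an uncontrolled number of times. We therefore need to know the homomorphism between the two groups in advance, with only its surjectivity left in doubt.

\begin{prop}\label{realize}
Fix a finite presentation $Q$ of a group $G$. Given a finite presentation of a group $H$, and a homomorphism $\phi:H\to G$ specified on the generators, one can compute a contact manifold $Y_\phi$ such that

(1) $Y_\phi$ has a Stein filling with fundamental group $H$;

(2) if $\phi$ is onto, then $Y_\phi\prec Y_Q\#U$.
\end{prop}

\begin{proof}
Suppose that $Q$ has $s$ generators and that $H$ has generators $h_1,\dots,h_m$. Let $M=M_m\#M_s$, where the first summand corresponds to the $h_i$ and the second to the generators of $Q$. Let $\Lambda\subset M$ be the union of $\Lambda_Q\subset M_s$ and a link, cancelling for the summand $M_m$, whose components represent $h_i\phi(h_i)^{-1}$. By (\ref{cancel}), $M(\Lambda)=Y_Q$. Moreover $\pi_1(M)/\ncl\Lambda=G$, and $h_i$ maps to $\phi(h_i)$.

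Let $\Lambda_0$ be a Legendrian link in the summand $M_m$ that consists of one knot spelling each relator of $H$, together with a small meridian of each of these knots. Since $\phi$ is a homomorphism, all components of $\Lambda_0$ lie in $\ncl\Lambda$. Let $\Lambda'$, $\Lambda''$ and $p$ be as in Proposition \ref{flex}. Write $\Lambda'=R\cup\mu$, where $R$ consists of the stabilized relators and $\mu$ of the stabilized meridians. Define
$$
Y_\phi=M_m(R).
$$
Property (1) is clear.

We check that $\Lambda'$ can be computed. A Legendrian isotopy in $M$ is certified by a finite sequence of moves on fronts \cite{Go}. A contactomorphism between manifolds given by surgery diagrams also has a finite certificate. Indeed, the diagrams can be converted into open books \cite{Av}, and by the Giroux correspondence \cite{Gi,BHH} the manifolds are contactomorphic if and only if these open books have conjugate positive stabilizations. So we can enumerate all triples $(\Lambda',\Lambda'',p)$ together with candidate certificates for the conclusions of Proposition \ref{flex}, and stop at the first valid one. The proposition guarantees that the search ends.

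To prove (2), note that $M(R)=Y_\phi\#M_s$, and that surgery on $\mu\cup\Lambda''$ in this manifold gives $Y_Q\#L_p$. This describes a Stein cobordism $W$ from $Y_\phi$ to $Y_Q\#L_p$. Killing the meridians $\mu$ in $\pi_1(M(R))$ gives $\pi_1(M)/\ncl R$. Hence
$$
\pi_1(W)=\pi_1(M)/\ncl{R\cup\Lambda''}.
$$
Since $\Lambda''$ contains a copy of $\Lambda$, this group is a quotient of $G$. The generators $h_i$ are represented by loops in $M_m-R$, and so by loops in $Y_\phi$. In $\pi_1(W)$ these loops map to the images of the elements $\phi(h_i)$. If $\phi$ is onto, it follows that $\pi_1(Y_\phi)\to\pi_1(W)$ is onto. Theorem \ref{trade}, relation (\ref{add}) and Proposition \ref{absorb} now give, for large $q$,
$$
Y_\phi\prec Y_Q\#L_p\#L_q\prec Y_Q\#L_{p+q}\prec Y_Q\#U. \qedhere
$$
\end{proof}

The required homomorphisms come from finitely presented approximations to Mihailova's subgroups of $F_n\times F_n$.

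\begin{lemma}\label{mih}
Let $n\geq2$. From a presentation $P=\langle x_1,\dots,x_n\mid r_1,\dots,r_k\rangle$ one can compute a finite presentation of a group $H$ and a homomorphism $\phi:H\to F_n\times F_n$ with the following properties. If $G_P$ is trivial, then $\phi$ is onto. If $G_P$ is nontrivial, then no homomorphism from $H$ to $F_n\times F_n$ is onto.
\end{lemma}

\begin{proof}
The generators of $H$ are $d_1,\dots,d_n,a_1,\dots,a_k$. Put $b_l=a_l^{-1}r_l(d_1,\dots,d_n)$. The relations are
$$
[\,ga_jg^{-1},\,b_l\,]=1,
$$
for all $j$ and $l$, where $g$ is either $1$ or one of the generators. Define $\phi=(\phi_1,\phi_2)$ by $\phi(d_i)=(x_i,x_i)$ and $\phi(a_j)=(r_j,1)$. Then $\phi(b_l)=(1,r_l)$, so the relations are respected. The image of $\phi$ consists of the pairs $(u,v)$ with $u=v$ in $G_P$. Thus $\phi$ is onto exactly when $G_P$ is trivial.

We claim that every surjection $\theta:H\to F_n$ is the composition of $\phi_1$ or $\phi_2$ with an automorphism of $F_n$. Suppose first that $\theta(a_j)\neq1$ and $\theta(b_l)\neq1$ for some $j$ and $l$. The centralizer $C$ of $\theta(b_l)$ is a maximal cyclic subgroup of $F_n$, so it is malnormal. It contains $\theta(a_j)$ and $\theta(g)\theta(a_j)\theta(g)^{-1}$ for every generator $g$. Hence it contains every $\theta(g)$, which is impossible because $\theta$ is onto.

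So $\theta$ kills all the $a_j$ or all the $b_l$. In either case, the quotient of $H$ by these elements is free on $d_1,\dots,d_n$, and the quotient map is $\phi_2$ or $\phi_1$, respectively. A surjection $F_n\to F_n$ is an automorphism, and the claim follows.

Now let $(\theta_1,\theta_2):H\to F_n\times F_n$ be onto. The maps $\theta_1$ and $\theta_2$ cannot factor through the same $\phi_i$, since $F_n\times F_n$ is not generated by $n$ elements. By the claim, $(\theta_1,\theta_2)$ is the composition of $\phi$ with an automorphism of $F_n\times F_n$. So $\phi$ is onto, and $G_P$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{to}]
Choose $n\geq2$ so that triviality is undecidable for presentations with $n$ generators. Let $Q$ be a finite presentation of $F_n\times F_n$, and put $Y_2=\widehat Y(Q,U)$. This manifold is hyperbolic. It is Stein fillable because $Y_Q\#U\prec Y_2$.

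Given a presentation $P$ with $n$ generators, compute $\phi:H\to F_n\times F_n$ by Lemma \ref{mih}, and then the Stein fillable manifold $Y_\phi$ by Proposition \ref{realize}. If $G_P$ is trivial, then $\phi$ is onto, and $Y_\phi\prec Y_Q\#U\prec Y_2$.

Conversely, suppose that $Y_\phi\prec Y_2$. By Lemma \ref{quot}, $Y_2$ has a Stein filling whose fundamental group is a quotient of $H$. By Corollary \ref{hyp}, this group surjects onto $F_n\times F_n$. Lemma \ref{mih} shows that $G_P$ is trivial. An algorithm for deciding whether $Y_\phi\prec Y_2$ would therefore decide the triviality of $G_P$.
\end{proof}

\begin{remark}
Presentations of the trivial group can be enumerated, so presentations of nontrivial groups cannot. The proof of Theorem \ref{from} thus shows that the diagrams of contact manifolds that are \emph{not} Legendrian surgeries on $S^3$ cannot be enumerated by an algorithm. Consequently, any effective list of computable obstructions misses some Stein fillable hyperbolic manifold that is not such a surgery.
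\end{remark}

\begin{remark}
Our proofs use both that the cobordisms have no 1-handles and that the number of components of the link is unrestricted. They do not determine whether the existence of a Stein cobordism with 1-handles, and in particular Stein fillability, is decidable. Nor do they cover surgeries on links with a bounded number of components.
\end{remark}

\end{document}
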